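# Random transpositions with cycle weights, a Fredholm determinant, and the Poisson–Dirichlet law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interchange process on the complete graph, reweighted by $\theta$ to the power of the number of cycles. For $\theta=2$ this is Tóth's representation of the mean-field quantum Heisenberg ferromagnet. For every real $\theta>0$ we find the critical point and prove that above it the long cycles follow the Poisson–Dirichlet law with parameter $\theta$. The case $\theta=1$ is a theorem of Schramm.

We also show that the permutation of the giant component is close in total variation to an explicit deformation of the Ewens measure. For $\theta>2$ the long cycles are already present at the critical point.

The proof rests on mixing over the number of vertices. The mixed partition function is a Fredholm determinant, and its logarithm expands in traces of nonnegative matrices.

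**Contents**

§0. Introduction
§1. The weighted interchange process. Connected ensembles
§2. The mixed partition function as a Fredholm determinant
§3. Asymptotics of the connected weights
§4. Connection with the Ewens measures
§5. The giant component. The Poisson–Dirichlet limit
§6. Appendix: the maxima of the function $\Psi$
References

## §0. Introduction

Let $\mathfrak S_n$ be the symmetric group of degree $n$, and let $\ell(\sigma)$ be the number of cycles of $\sigma\in\mathfrak S_n$. Starting from the identity, apply each transposition at the jump times of its own Poisson clock of rate one. Stop at time $t=\beta/n$, and reweight the law of the resulting permutation by $\theta^{\ell(\sigma)}$. We are interested in the cycles of $\sigma$ as $n\to\infty$, with $\beta>0$ and $\theta>0$ fixed.

The weight comes from quantum spin systems. For $\theta=2$ the model describes the spin-$\frac12$ Heisenberg ferromagnet, and long cycles correspond to spontaneous magnetization [T2]. Goldschmidt, Ueltschi and Windridge [GUW] conjectured that the long cycles, divided by their total length, follow the Poisson–Dirichlet law $PD(\theta)$. This is the law of the decreasing rearrangement of
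$$
V_1,\quad (1-V_1)V_2,\quad (1-V_1)(1-V_2)V_3,\ \dots,
$$
where the $V_i$ are independent with density $\theta(1-v)^{\theta-1}$ on $(0,1)$. The conjecture was made for lattices of dimension at least three. The model above is its mean-field case.

For $\theta=1$ the mean-field statement is Schramm's theorem [S]; see [BK] for an approach by characters and [BKLM] for a version with reversals. For $\theta=2$ the free energy was found by Tóth [T1] and Penrose [P]; see also [AK]. Björnberg proved that long cycles exist when $\beta>\theta>1$ [B1], and found the critical point for integer $\theta$ [B2]. For integer $\theta$, Björnberg, Fröhlich and Ueltschi [BFU] computed the limits of a family of averages coming from spin observables. These limits agree with $PD(\theta)$, but are not known to determine the limit law. As far as we know, convergence to $PD(\theta)$ has not been proved for any $\theta\ne1$.

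Our main result (Theorem 5.1) settles the mean-field conjecture for all $\theta>0$ and all $\beta>0$. Put
$$
\beta_c=\theta\quad(\theta\le2),\qquad
\beta_c=\frac{2(\theta-1)}{\theta-2}\,\log(\theta-1)\quad(\theta>2).
\tag{0.1}
$$
Call the pair $(\theta,\beta)$ *ordered* if $\beta>\beta_c$, or if $\theta>2$ and $\beta=\beta_c$. For an ordered pair let $\zeta$ be the largest root in $(0,1)$ of
$$
e^{\beta\zeta}=\frac{1+(\theta-1)\zeta}{1-\zeta}.
\tag{0.2}
$$
We prove that in the ordered case the cycle lengths, divided by $\zeta n$, converge to $PD(\theta)$. In all other cases the longest cycle has length $o(n)$.

Formulas (0.1) and (0.2) are those of the random-cluster model on the complete graph [BGJ]. There is one difference. For $\theta>2$ and $\beta=\beta_c$ that model has two phases, each of positive probability [LL], whereas here the ordered phase has probability tending to one.

In fact we describe all the cycles of the giant component at once. For $y>0$ set
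$$
a(y)=\frac{y}{1-e^{-y}},\qquad b(y)=\frac{y}{e^y-1},\qquad
w_k(y)=\frac{k^k}{(k-1)!}\int_{b(y)}^{a(y)}x^{k-1}e^{-kx}\,dx .
\tag{0.3}
$$
The permutation of the giant component is close in total variation to the random permutation in which each $k$-cycle has weight $\theta w_k(\beta\zeta)$. For $\theta=1$ this strengthens Schramm's theorem.

The method comes from the paper of Borodin and Olshanski on z-measures [BO]. They mix distributions on Young diagrams over the number of boxes, after which the total mass becomes a Fredholm determinant $\det(1+L)$. Our model has a similar mixture. For fixed $t$, with expectation taken before reweighting,
$$
\sum_{n\ge0}\frac{x^n}{n!}\,e^{t\binom n2}\,\mathbb E\,\theta^{\ell(\sigma)}
=\sum_\lambda x^{|\lambda|}\Big(\frac{\dim\lambda}{|\lambda|!}\Big)^2
\prod_{(i,j)\in\lambda}(\theta+j-i)\,e^{t(j-i)} .
$$
Up to normalization, the summand is the mixed z-measure with $z=\theta$, $z'=\infty$, multiplied by an exponential of the contents. For integer $\theta$ the terms are nonnegative, and one can look for the dominant diagram. For other $\theta$ they have both signs.

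We therefore pass to the determinant, keeping a separate variable for each cycle length. Its logarithm expresses the weight of a permutation of a connected component as an alternating sum of traces. The traces in which two long cycles are kept apart turn out to be exponentially small. Thus the weight hardly depends on how the long cycles share their total length, and this leads to the Ewens measure.

The series we use is the generating function of simple Hurwitz numbers, which is a tau function [O1]. Our trace expansion is a discrete relative of Okounkov's formula for intersection numbers [O2]; for other formulas for connected Hurwitz numbers see [DYZ]. What matters here is a form of the expansion that can be estimated uniformly. We do not treat lattices or loop models with reversals.

The model is reduced to its connected part in §1, and the determinant is computed in §2. The asymptotics of the connected weights are found in §3 and turned into a limit theorem in §4. In §5 we determine the size of the giant component and finish the proof. A calculus lemma needed in §5 is proved in §6.

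## §1. The weighted interchange process. Connected ensembles

Fix $t>0$ and $\theta>0$, and put $\Theta=\max(\theta,\theta^{-1})$. Let $\omega$ be a Poisson process of unit intensity on
$$
\{\text{two-element subsets of }\{1,\dots,n\}\}\times[0,t].
$$
Its points are called *links*. Let $\sigma_s$ be the product of the transpositions given by the links up to time $s$, with later factors on the left, and write $\sigma=\sigma_t$. Each link either merges two cycles or splits one. We denote by $\mathbb P_{n,t,\theta}$ the probability measure whose density with respect to the law of $\omega$ is proportional to $\theta^{\ell(\sigma)}$.

The cycle lengths of a permutation are written $\mu_1\ge\mu_2\ge\cdots$, and $\alpha_k$ is the number of its $k$-cycles. The links form a multigraph on the vertices. Every cycle of $\sigma$ lies in one connected component of this multigraph.

For $\sigma\in\mathfrak S_m$ put
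$$
\Phi(\sigma)=\sum_{r\ge0}\frac{t^r}{r!}\,
\#\{(\tau_1,\dots,\tau_r):\ \tau_r\cdots\tau_1=\sigma\},
$$
where the $\tau_i$ are transpositions. Before reweighting, $\sigma$ has probability $e^{-t\binom m2}\Phi(\sigma)$. Let $F(\sigma)$ be the same sum restricted to sequences whose multigraph is connected. Both are class functions, so they make sense for a permutation of any finite set. Define
$$
Z_m^\circ=\sum_{\sigma\in\mathfrak S_m}\theta^{\ell(\sigma)}F(\sigma),\qquad
M_{m,t}(\sigma)=\frac{\theta^{\ell(\sigma)}F(\sigma)}{Z_m^\circ}.
$$
We call $M_{m,t}$ the *connected ensemble*. It is the law of $\sigma$ under $\mathbb P_{m,t,\theta}$, conditioned on connectedness.

Links in different components commute and may be interleaved in any order. Hence
$$
\Phi(\sigma)=\sum\ \prod_I F(\sigma|_I),
\tag{1.1}
$$
where the sum is over partitions of the vertex set into $\sigma$-invariant blocks $I$. The same observation gives the following.

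**Proposition 1.1.** *Under $\mathbb P_{n,t,\theta}$, the probability that the components form a given partition $\{I\}$ is proportional to $\prod_I Z^\circ_{|I|}$. Given the components, the permutations $\sigma|_I$ are independent with laws $M_{|I|,t}$.*

We need two elementary estimates.

**Proposition 1.2.** *For all $m\ge1$,*
$$
\theta\,m^{m-2}t^{m-1}\le Z_m^\circ\le\theta\,m^{m-2}t^{m-1}e^{\Theta tm^2/2}.
$$

*Proof.* In a connected sequence of $r$ transpositions, exactly $m-1$ terms join two components of the multigraph formed by the preceding terms. Each of these is a merge. Thus $1\le\ell\le1+(r-m+1)$, and $\theta^\ell\le\theta\,\Theta^{r-m+1}$.

The sequences with $r=m-1$ are the orderings of the $m^{m-2}$ trees, and they give the lower bound. For general $r$, choose a spanning tree and the positions of its edges. This shows that there are at most
$$
m^{m-2}\,\frac{r!}{(r-m+1)!}\binom m2^{r-m+1}
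$$
connected sequences. Summation over $r$ gives the upper bound. $\square$

The idea of counting splits with a short piece goes back to [S]. For weighted models it is used in [AKM].

**Proposition 1.3.** *Under $M_{m,t}$ we have $\mathbb E\,\alpha_k\le2\Theta\,tmk$ for $k<m$.*

*Proof.* Call a link a *$k$-split* if it splits a cycle and one of the two pieces has length at most $k$. Let $\omega$ be connected, and let $I$ be the support of a $k$-cycle of $\sigma$. Consider the last link with exactly one endpoint in $I$, and let $s$ be its time.

The later transpositions preserve $I$, so $I$ is invariant under $\sigma_s$. Hence the endpoints of this link lie in different cycles of $\sigma_s$, one of which is contained in $I$. The link is therefore a $k$-split. A link has two endpoints, so $\alpha_k$ is at most twice the number of $k$-splits.

Now insert a link $e$ at time $s$ into an arbitrary configuration $\omega$. It is a $k$-split for at most $mk$ choices of its endpoints. For these choices the endpoints are already connected in $\omega$, so $\omega\cup\{e\}$ is connected if and only if $\omega$ is. The insertion multiplies the final permutation by a transposition, and so changes $\ell$ by $\pm1$. By the Mecke formula for the Poisson process,
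$$
\mathbb E\big[\theta^\ell\,\mathbf 1_{\rm conn}\cdot\#\{k\text{-splits}\}\big]
\le\Theta\,tmk\;\mathbb E\big[\theta^\ell\,\mathbf 1_{\rm conn}\big].
$$
This proves the claim. $\square$

## §2. The mixed partition function as a Fredholm determinant

Let $p_1,p_2,\dots$ be independent variables with $\deg p_k=k$, and put $p_\sigma=\prod_ip_{\mu_i}$. Keeping $t$ fixed, we mix over all sizes:
$$
\Xi=\sum_{n\ge0}\frac1{n!}\sum_{\sigma\in\mathfrak S_n}\Phi(\sigma)\,p_\sigma .
$$
This is a formal power series. By (1.1) and the exponential formula,
$$
\log\Xi=\sum_{m\ge1}\frac1{m!}\sum_{\sigma\in\mathfrak S_m}F(\sigma)\,p_\sigma .
\tag{2.1}
$$

Define polynomials $h_K$ by
$$
H(u)=\sum_{K\ge0}h_Ku^K=\exp\sum_{k\ge1}\frac{p_ku^k}{k}.
$$
For $K\ge1$ introduce the matrix
$$
A_K(i,j)=e^{tK(K-1)/2-tKj}\,\frac{(1-e^{-tK})^{K+i-j}}{(K+i-j)!},
\qquad i,j\in\mathbb Z_+=\{0,1,2,\dots\},
\tag{2.2}
$$
with the convention $1/r!=0$ for $r<0$. Its entries are nonnegative and have a finite sum.

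**Theorem 2.1.** *We have $\Xi=\det(1+L)$ with $L=\sum_{K\ge1}h_KA_K$. That is,*
$$
\log\Xi=\sum_{d\ge1}\frac{(-1)^{d-1}}d
\sum_{K_1,\dots,K_d\ge1}h_{K_1}\cdots h_{K_d}\operatorname{tr}(A_{K_1}\cdots A_{K_d}).
\tag{2.3}
$$

*Proof.* We use standard facts about characters and Schur functions $s_\lambda$ from [Ma, Ch. I]. The sum of all transpositions acts in the irreducible representation $\lambda$ as the scalar $\operatorname{cont}(\lambda)=\sum_{(i,j)\in\lambda}(j-i)$. Also, $\Phi(\sigma)$ is the coefficient of $\sigma$ in the exponential of $t$ times this sum. The Frobenius character formula therefore gives
$$
\Xi=\sum_\lambda\frac{\dim\lambda}{|\lambda|!}\,e^{t\operatorname{cont}(\lambda)}\,s_\lambda .
$$

Let $\Xi_N$ be the part of this sum over diagrams with at most $N$ rows. It agrees with $\Xi$ in degrees up to $N$. Such diagrams correspond to the integer sequences $y_1<\dots<y_N\le N-1$ by the rule $y_r=r-1-\lambda_r$. Put $Q(y)=e^{t(y+1/2)^2/2}$. Then, with $0\le i,j<N$,
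$$
s_\lambda=\det[h_{j-y_r}],\qquad
\frac{\dim\lambda}{|\lambda|!}=\det\Big[\frac1{(i-y_r)!}\Big],\qquad
e^{t\operatorname{cont}(\lambda)}=\frac{\prod_rQ(y_r)}{\prod_jQ(j)} .
$$
Apply the Cauchy–Binet formula, as in [G], and substitute $y=j-K$. We get
$$
\Xi_N=\det\Big[\sum_{K\ge0}h_KB_K(i,j)\Big]_{0\le i,j<N},\qquad
B_K(i,j)=\frac{e^{tK(K-1)/2-tKj}}{(K+i-j)!}.
$$

The matrix $B_0$ is lower unitriangular, and $B_0^{-1}(i,j)=(-1)^{i-j}/(i-j)!$. Writing $(N)$ for truncation to the first $N$ rows and columns, we have
$$
\Xi_N=\det\Big(1+\sum_{K\ge1}h_K\,B_K^{(N)}(B_0^{-1})^{(N)}\Big).
$$
The binomial theorem gives $B_KB_0^{-1}=A_K$. For $K\ge1$ the entries of $B_K$ are absolutely summable, and the absolute row sums of $B_0^{-1}$ are at most $e$. By dominated convergence, $B_K^{(N)}(B_0^{-1})^{(N)}\to A_K$ in the norm $\sum_{i,j}|X(i,j)|$.

Traces of products are continuous in this norm. Each homogeneous component of the expansion of $\log\Xi_N$ in traces contains finitely many terms. Letting $N\to\infty$, we obtain (2.3). $\square$

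For a set $J$ of cycles, let $\mu(J)$ denote their total length.

**Corollary 2.2.** *For any permutation $\sigma$,*
$$
F(\sigma)=\sum_{(J_1,\dots,J_d)}(-1)^{d-1}
\operatorname{tr}\big(A_{\mu(J_1)}\cdots A_{\mu(J_d)}\big),
\tag{2.4}
$$
*where the sum is over the cyclically ordered partitions of the set of cycles of $\sigma$ into nonempty blocks.*

*Proof.* For a partition $\nu$, let $\partial_\nu$ denote the operator $\prod_i\nu_i\,\partial/\partial p_{\nu_i}$ followed by evaluation at $p=0$. Applied to (2.1), $\partial_\mu$ gives $F(\sigma)$.

Since $k\,\partial h_K/\partial p_k=h_{K-k}$, the number $\partial_\mu(h_{K_1}\cdots h_{K_d})$ counts the ordered partitions $(J_1,\dots,J_d)$ with $\mu(J_r)=K_r$. The factor $1/d$ in (2.3) replaces linear orders by cyclic ones. $\square$

For an $m$-cycle, (2.4) has a single term, and we recover the known value
$$
G_m:=\operatorname{tr}A_m=\frac{(2\sinh(tm/2))^{m-1}}{m!}.
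$$
For the identity in $\mathfrak S_2$ it gives $\sinh t-(1-e^{-t})=\cosh t-1$, as it should.

We now rewrite $A_K$ in a form suited to estimates. Put
$$
S(y)=\frac{2\sinh(y/2)}y,\qquad \pi_K(r)=e^{-K}\frac{K^r}{r!}.
$$
The function $S$ is increasing on $[0,\infty)$. With $a,b$ as in (0.3), direct calculation gives
$$
\begin{gathered}
0<b<1<a,\qquad a-b=y,\qquad b/a=e^{-y},\qquad S=e^{y/2}/a,\\
S(y)=S(y/2)\cosh(y/4),\qquad (y\log S(y))'=b-1-\log b .
\end{gathered}
\tag{2.5}
$$

**Proposition 2.3.** *Let $P_K(i,j)=a(tK)^{-i}\,\pi_K(K+i-j)\,b(tK)^j$. All row and column sums of $P_K$ are at most $1$. If $K_1+\dots+K_d=m$, then*
$$
\operatorname{tr}(A_{K_1}\cdots A_{K_d})
=t^me^{m-tm/2}\prod_{r=1}^dS(tK_r)^{K_r}\cdot\operatorname{tr}(P_{K_1}\cdots P_{K_d}).
\tag{2.6}
$$
*In particular,*
$$
G_m=t^me^{m-tm/2}S(tm)^m\,\frac{\pi_m(m)}{1-e^{-tm}} .
\tag{2.7}
$$

*Proof.* The first claim follows from $b<1<a$. By (2.2) and (2.5),
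$$
A_K(i,j)=t^Ke^{K-tK/2}S(tK)^K\,t^{i-j}P_K(i,j).
$$
The factors $t^{i-j}$ cancel in each term of the trace. $\square$

## §3. Asymptotics of the connected weights

In this section and the next we assume that
$$
m\to\infty,\qquad tm\to\gamma\in(0,\infty).
\tag{3.1}
$$
When no argument is shown, $a$, $b$ and $w_k$ are evaluated at $\gamma$. By (2.5),
$$
\xi:=be^{1-b}=ae^{1-a}\in(0,1).
$$
Differentiating the Poisson tail in its parameter, we can write (0.3) as
$$
1-w_k=e^{-kb}\sum_{r\ge k}\frac{(kb)^r}{r!}+e^{-ka}\sum_{r<k}\frac{(ka)^r}{r!}.
\tag{3.2}
$$
The first term equals $\xi^k\sum_{r\ge k}\pi_k(r)b^{r-k}$, and the second equals $\xi^k\sum_{r<k}\pi_k(r)a^{r-k}$. Hence
$$
0<w_k<1,\qquad 1-w_k\le\xi^k .
\tag{3.3}
$$

Put $w(\sigma)=\prod_iw_{\mu_i}$. For $D\ge1$ let
$$
\mathcal T_m(D)=\{\sigma\in\mathfrak S_m:\ \alpha_k\le Dk^3\text{ for all }k\}.
$$
By (3.3), on this set
$$
w(\sigma)\ge\prod_kw_k^{Dk^3}>0 .
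\tag{3.4}
$$

**Theorem 3.1.** *In the regime (3.1), for every fixed $D$,*
$$
F(\sigma)=G_m\,w(\sigma)\,(1+o(1))
$$
*uniformly in $\sigma\in\mathcal T_m(D)$.*

The proof uses two lemmas. The first says that a trace is small unless one block carries almost all the length.

**Lemma 3.2.** *There are $C,c>0$, depending only on $\gamma$, such that for large $m$ and all decompositions $m=K_1+\dots+K_d$,*
$$
\operatorname{tr}(A_{K_1}\cdots A_{K_d})\le C\,G_m\,e^{-c(m-\max_rK_r)}.
$$

*Proof.* By cyclicity assume that $K_1$ is the largest. Then $K_r\le m/2$ for $r\ge2$, and (2.5) gives
$$
\prod_rS(tK_r)^{K_r}\le S(tm)^m\,\cosh(tm/4)^{-(m-K_1)}.
\tag{3.5}
$$

The matrix $X=P_{K_2}\cdots P_{K_d}$ has column sums at most $1$, and $\pi_K(r)\le\pi_K(K)$ for all $r$. Therefore
$$
\operatorname{tr}(P_{K_1}X)=\sum_{i,j}P_{K_1}(i,j)X(j,i)
\le\frac{\pi_{K_1}(K_1)}{1-1/a(tK_1)} .
$$
We have $\pi_K(K)\asymp K^{-1/2}$, and $1-1/a(y)\asymp y$ for $0<y\le2\gamma$. So the right side is at most a constant times $\pi_m(m)(m/K_1)^{3/2}$.

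Now divide (2.6) by (2.7). Since $m/K_1\le1+(m-K_1)$, the power of $m/K_1$ is absorbed by the exponential factor in (3.5). $\square$

**Lemma 3.3.** *Fix a partition $\nu$. If $\sigma$ has cycles of lengths $\nu_1,\nu_2,\dots$ and one more cycle of length $m-|\nu|$, then $F(\sigma)/G_m\to\prod_iw_{\nu_i}$.*

*Proof.* For a Laurent series $g(u)$ with absolutely summable coefficients, let $T(g)$ be the Toeplitz matrix on $\mathbb Z_+$ whose $(i,j)$ entry is the coefficient of $u^{i-j}$ in $g$. Put $f(u)=e^{u-1}/u$. Let $\mathbf b$ be the row vector $(b^j)_{j\ge0}$ and $\mathbf a$ the column vector $(a^{-i})_{i\ge0}$. Note that $(1-e^{-\gamma})\,\mathbf b\,\mathbf a=1$.

We first find the limit of a single trace. Fix $k_1,\dots,k_d$ with sum $k$, and let $K=m-k$. Then:

- $S(tK)^K/S(tm)^m\to\xi^k$, by the last identity in (2.5), and $S(tk_r)\to1$.
- $P_{k_r}\to T(f^{k_r})$ entrywise. The same holds for products, because $P_{k_r}(i,j)=0$ for $j>i+k_r$. All entries of these products are at most $1$.
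- $P_K(i,j)/\pi_m(m)\to a^{-i}b^j$, with a bound $Cq^{i+j}$ for some $q<1$.

By (2.6), (2.7) and dominated convergence,
$$
\frac{\operatorname{tr}(A_KA_{k_1}\cdots A_{k_d})}{G_m}\longrightarrow
(1-e^{-\gamma})\,\xi^k\;\mathbf b\,T(f^{k_1})\cdots T(f^{k_d})\,\mathbf a .
$$

The sum (2.4) has a bounded number of terms. In each of them, put first the block containing the long cycle. This block may contain any subset of the short cycles, and the other blocks form an ordered partition of the rest. Counting as in Corollary 2.2, we find that $\lim F(\sigma)/G_m=\partial_\nu\Lambda$, where
$$
\Lambda=H(1)\,(1-e^{-\gamma})\;\mathbf b\,
\Big(1+\sum_{k\ge1}h_k\,\xi^k\,T(f^k)\Big)^{-1}\mathbf a .
$$
Here the inverse is taken in formal power series in the $p_k$.

The matrix in parentheses equals $T(e^g)$, with $g=\sum_kp_k\xi^kf^k/k$. Write $g=g_-+g_+$, where $g_-$ contains the negative powers of $u$ and $g_+$ the nonnegative ones. The Wiener–Hopf factorization $T(e^g)=T(e^{g_-})T(e^{g_+})$ gives
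$$
T(e^g)^{-1}=T(e^{-g_+})\,T(e^{-g_-}).
$$
Directly from the definition of $T$,
$$
\mathbf b\,T(e^{-g_+})=e^{-g_+(b)}\,\mathbf b,\qquad
T(e^{-g_-})\,\mathbf a=e^{-g_-(a)}\,\mathbf a .
$$
Hence $\Lambda=H(1)\exp(-g_+(b)-g_-(a))$. The coefficient of $p_k/k$ in $g_+(b)+g_-(a)$ is the right side of (3.2). Thus
$$
\Lambda=\exp\sum_k\frac{w_kp_k}k,
$$
and $\partial_\nu\Lambda=\prod_iw_{\nu_i}$. $\square$

*Proof of Theorem 3.1.* Fix an integer $R$, and call a cycle *long* if its length exceeds $R$. For $\sigma\in\mathcal T_m(D)$ the other cycles have total length at most $DR^5$, so long cycles exist when $m$ is large. Let $\sigma'$ be a permutation obtained by replacing all long cycles with one cycle of the same total length.

The terms of (2.4) in which all long cycles lie in one block add up to exactly $F(\sigma')$. In each remaining term choose a block of maximal total length, and let $J$ be the set of cycles outside it. Then $J$ contains a long cycle, so $\mu(J)>R$. A given $J$ arises from at most $|J|^{|J|}$ terms, since this bounds the number of its ordered partitions. Lemma 3.2 yields
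$$
|F(\sigma)-F(\sigma')|\le C\,G_m\sum_{J:\ \mu(J)>R}|J|^{|J|}e^{-c\mu(J)}.
$$

There are at most $Dk^4$ cycles of length at most $k$. So at least half of the cycles in $J$ have length at least $(|J|/2D)^{1/4}$. Thus $\mu(J)$ is at least a constant times $|J|^{5/4}$, and $|J|^{|J|}\le C_De^{c\mu(J)/3}$. It follows that
$$
\frac{|F(\sigma)-F(\sigma')|}{G_m}
\le CC_D\,e^{-cR/3}\prod_{k\ge1}(1+e^{-ck/3})^{Dk^3}.
\tag{3.6}
$$
The infinite product converges.

There are only finitely many possibilities for $(\alpha_1,\dots,\alpha_R)$. By Lemma 3.3,
$$
F(\sigma')/G_m-\prod_{k\le R}w_k^{\alpha_k}\to0
$$
uniformly on $\mathcal T_m(D)$. By (3.3), the product here differs from $w(\sigma)$ by at most $D\sum_{k>R}k^3\xi^k$.

Let $m\to\infty$ and then $R\to\infty$. We obtain $F(\sigma)/G_m-w(\sigma)\to0$ uniformly, and (3.4) turns this into the relative estimate. $\square$

## §4. Connection with the Ewens measures

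The Ewens measure on $\mathfrak S_m$ is
$$
E_m(\sigma)=\frac{\theta^{\ell(\sigma)}}{(\theta)_m},\qquad
(\theta)_m=\theta(\theta+1)\cdots(\theta+m-1).
$$
Under $E_m$ the counts $(\alpha_k)$ converge to independent Poisson variables with means $\theta/k$, and $(\mu_i/m)$ converges to $PD(\theta)$ [ABT]. Convergence of sequences is understood in the sense of finite-dimensional distributions.

We shall also use the following identity, which is immediate from the definition. Fix $k_1,\dots,k_s$ with sum $k$. Sum a class function of the remaining permutation over all ordered choices of distinct cycles of these lengths. The $E_m$-expectation of this sum is the $E_{m-k}$-expectation of the class function, multiplied by
$$
\frac{m!\,(\theta)_{m-k}}{(m-k)!\,(\theta)_m}\prod_{r=1}^s\frac\theta{k_r}.
$$
The first factor tends to $1$ for fixed $k$, and is bounded for $k\le m/2$. By the method of moments, the two limits above hold jointly and are independent. Moreover, $\mathbb E\,\alpha_k$ is bounded uniformly in $k$ and $m$, since $\alpha_k\le1$ for $k>m/2$.

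Define the *deformed Ewens measure* $E_m^\gamma$ and a constant $\kappa(\gamma)>0$ by
$$
E_m^\gamma(\sigma)=\frac{w(\sigma)\,E_m(\sigma)}{\sum_{\sigma'}w(\sigma')E_m(\sigma')},
\qquad
\kappa(\gamma)=\exp\Big(-\sum_{k\ge1}\frac{1-w_k}k\Big).
$$

**Proposition 4.1.** *The denominator in the definition of $E_m^\gamma$ tends to $\kappa(\gamma)^\theta$. Under $E_m^\gamma$ the counts $(\alpha_k)$ converge to independent Poisson variables with means $\theta w_k/k$, and $(\mu_i/m)$ converges to $PD(\theta)$. The two limits hold jointly and are independent.*

*Proof.* By (3.3), the $L^1(E_m)$-distance between $w(\sigma)$ and $\prod_{k\le R}w_k^{\alpha_k}$ is $O(\sum_{k>R}\xi^k)$, uniformly in $m$. Reweighting a Poisson variable $\alpha$ of mean $\theta/k$ by $w_k^\alpha$ produces a Poisson variable of mean $\theta w_k/k$, with normalizing constant $e^{-\theta(1-w_k)/k}$. Apply the joint convergence under $E_m$, and then let $R\to\infty$. $\square$

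**Theorem 4.2.** *In the regime (3.1), the total variation distance between $M_{m,t}$ and $E_m^\gamma$ tends to zero. Moreover,*
$$
Z_m^\circ\sim\kappa(\gamma)^\theta\,(\theta)_m\,G_m .
\tag{4.1}
$$

*Proof.* By Proposition 1.3 and Markov's inequality, the complement of $\mathcal T_m(D)$ has $M_{m,t}$-measure at most
$$
\sum_k\frac{2\Theta\,tmk}{Dk^3}=O(1/D).
$$
The same bound holds for $E_m$, and hence for $E_m^\gamma$, whose density with respect to $E_m$ is bounded.

By Theorem 3.1 and Proposition 4.1, uniformly on $\mathcal T_m(D)$,
$$
M_{m,t}(\sigma)=r_m\,E_m^\gamma(\sigma)\,(1+o(1)),\qquad
r_m=\frac{\kappa(\gamma)^\theta(\theta)_mG_m}{Z_m^\circ}.
$$
Summing over $\mathcal T_m(D)$ gives $\limsup|r_m-1|=O(1/D)$. As $D$ is arbitrary, $r_m\to1$, which is (4.1). The upper limit of the total variation distance is then $O(1/D)$ for every $D$, and so is zero. $\square$

**Remark 4.3.** One can sum the series for $\kappa$ by differentiating the two terms of (3.2) in $b$ and in $a$. The result is $\kappa(\gamma)=(1-b)(1-e^{-\gamma})$. For $\theta=1$, formula (4.1) then says that the multigraph is connected with probability asymptotic to
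$$
\Big(1-\frac\gamma{e^\gamma-1}\Big)(1-e^{-tm})^m .
$$
This agrees with Stepanov's formula for random graphs [St]. The remark is not used below.

## §5. The giant component. The Poisson–Dirichlet limit

We return to the measure $\mathbb P_{n,t,\theta}$, with $t=\beta/n$. Let $V$ be a largest component.

**Theorem 5.1.** *Fix $\theta>0$ and $\beta>0$, and let $n\to\infty$.*

(i) *If $(\theta,\beta)$ is not ordered, then $|V|/n\to0$ in probability. In particular, $\mu_1/n\to0$ in probability.*

(ii) *If $(\theta,\beta)$ is ordered, then $|V|/n\to\zeta$ in probability, and*
$$
\Big(\frac{\mu_1}{\zeta n},\frac{\mu_2}{\zeta n},\dots\Big)\longrightarrow PD(\theta)
$$
*in distribution.*

(iii) *In the ordered case, the total variation distance between the conditional law of $\sigma|_V$ given $V$ and the measure $E_{|V|}^{\beta\zeta}$ tends to zero in probability. The numbers of $k$-cycles in $V$ converge to independent Poisson variables with means $\theta w_k(\beta\zeta)/k$, independent of the limit in* (ii).

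In view of §4, it remains to find the sizes of the components. Put
$$
q_m=\frac{Z_m^\circ}{m!\,t^m},\qquad
q_m^0=\frac\theta t\,\frac{m^{m-2}}{m!},\qquad
\sum_{j\ge0}W_jx^j=\exp\sum_{m\ge1}q_mx^m,
$$
the last being a formal series. By Proposition 1.1, the probability of having exactly $N_m$ components of size $m$ for every $m$ is
$$
\frac1{W_n}\prod_m\frac{q_m^{N_m}}{N_m!},\qquad \sum_mmN_m=n.
\tag{5.1}
$$
Proposition 1.2 reads
$$
q_m^0\le q_m\le q_m^0\,e^{\Theta tm^2/2}.
\tag{5.2}
$$
For each fixed $\varepsilon>0$, formulas (4.1) and (2.7) give
$$
q_m\asymp n^{\theta-3/2}\,e^m\,S(tm)^m\qquad(\varepsilon n\le m\le n).
\tag{5.3}
$$
The estimate is uniform in $m$, because every sequence of such $m$ has a subsequence satisfying (3.1).

For $0<v\le1$ and $x=ve^{-v}$, the classical generating functions of trees are
$$
\sum_mq_m^0x^m=\frac\theta t\Big(v-\frac{v^2}2\Big),\qquad
\sum_mmq_m^0x^m=\frac\theta t\,v .
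\tag{5.4}
$$
For $0<\rho\le1$ set $v(\rho)=\min(1,\beta\rho/\theta)$ and
$$
\psi(\rho)=\frac\theta\beta\Big(v-\frac{v^2}2\Big)+\rho\,(v-\log v),\qquad v=v(\rho).
$$
Put $\psi(0)=0$. If $v=v(j/n)$ and $x=ve^{-v}$, then
$$
x^{-j}\exp\sum_mq_m^0x^m=e^{n\psi(j/n)}.
\tag{5.5}
$$
Finally, introduce the continuous function
$$
\Psi(y)=y+y\log S(\beta y)+\psi(1-y),\qquad0\le y\le1 .
$$

**Lemma 5.2.** *The set of maximum points of $\Psi$ is $\{0\}$ if $(\theta,\beta)$ is not ordered. It is $\{\zeta\}$ if $\beta>\beta_c$, and $\{0,\zeta\}$ if $\theta>2$ and $\beta=\beta_c$. If $0$ is a maximum point, then $\beta\le\theta$, with strict inequality when $\theta>2$. In the ordered case $\beta(1-\zeta)<\theta$.*

This is proved in §6.

**Proposition 5.3.** *In probability, $|V|/n$ tends to $\zeta$ in the ordered case and to $0$ otherwise. The size of the second largest component, divided by $n$, tends to $0$ in probability.*

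*Proof.* *Lower bound for $W_n$.* Let $1\le j\le\min(n,\theta n/\beta)$, and take $x$ as in (5.5). Let $X_m$ be independent Poisson variables with means $q_m^0x^m$, and put $X=\sum_mmX_m$. By (5.4), $\mathbb EX=j$. By (5.2) and (5.5),
$$
W_j\ge e^{n\psi(j/n)}\,\mathbb P(X=j).
\tag{5.6}
$$
Write $X=X_1+X'$, and note that $\mathbb EX_1=\theta xn/\beta$.

Suppose first that $(\theta,\beta)$ is not ordered, and take $j=n$. Then $x$ does not depend on $n$, and $X'$ is a sum of $n$ independent copies of a fixed integrable variable. Hence $X'=\mathbb EX'+o(n)$ in probability. The variable $X_1$ takes any integer value within $o(n)$ of its mean with probability $e^{-o(n)}$. Therefore
$$
W_n\ge e^{n\Psi(0)-o(n)}.
\tag{5.7}
$$

In the ordered case take $m=\lfloor\zeta n\rfloor$ and $j=n-m$. By Lemma 5.2, $v(j/n)$ stays away from $0$ and $1$, so $\operatorname{Var}X'=O(n)$. Chebyshev's inequality for $X'$ and Stirling's formula for $X_1$ give $\mathbb P(X=j)\ge cn^{-1/2}$. From the identity $nW_n=\sum_kkq_kW_{n-k}$ we get $W_n\ge(m/n)q_mW_j$. With (5.3) and (5.6), this yields
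$$
W_n\ge c\,n^{\theta-2}\,e^{n\Psi(\zeta)}.
\tag{5.8}
$$

*Upper bound.* Fix $\varepsilon>0$. Let $K_1\ge\dots\ge K_d$ be the component sizes exceeding $\varepsilon n$, and let $Y$ be their sum. If $d=0$, put $K_1=Y=0$. There are at most polynomially many choices of these sizes, since $d\le1/\varepsilon$.

For $m\le\varepsilon n$ we have $q_m\le q_m^0e^{\Theta\beta\varepsilon m/2}$. By (5.5), the sum of the factors in (5.1) over all arrangements of the smaller components is at most
$$
\exp\big(n\psi(1-Y/n)+\Theta\beta\varepsilon n/2\big).
$$
To the large components apply (5.3) and inequality (3.5), with $Y$ in place of $m$. The contribution to $W_n$ of the given $K_1,\dots,K_d$ is then at most
$$
n^{C(\varepsilon)}\exp\big(n\Psi(Y/n)+\Theta\beta\varepsilon n/2\big)\,
\cosh(tY/4)^{-(Y-K_1)}.
\tag{5.9}
$$

Fix $\delta>0$. If $Y/n$ is at distance at least $\delta$ from the maximum points of $\Psi$, then $\Psi(Y/n)$ is less than $\max\Psi$ by a positive amount depending only on $\delta$. If $Y-K_1>\delta n$, the last factor in (5.9) is at most $\cosh(\beta\delta/4)^{-\delta n}$.

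Choose $\varepsilon<\delta$ so small that $\Theta\beta\varepsilon/2$ is less than both of these exponential rates. Comparing with (5.7) and (5.8), we conclude that with probability tending to one, $Y/n$ is within $\delta$ of a maximum point and $Y-K_1\le\delta n$. By Lemma 5.2 this proves the proposition, except when $\theta>2$ and $\beta=\beta_c$.

*The critical point for $\theta>2$.* Here we must exclude the event that all components have size at most $\delta n$. Take $v=\beta/\theta<1$ and $x=ve^{-v}<e^{-1}$. The contribution of this event to $W_n$ is at most
$$
x^{-n}\exp\sum_{m\le\delta n}q_mx^m .
$$
By (5.2) and the inequality $tq_m^0\le\theta e^m$,
$$
\sum_{m\le\delta n}(q_m-q_m^0)\,x^m
\le\frac{\theta\Theta}2\sum_{m\ge1}m^2\big(ex\,e^{\Theta\beta\delta/2}\big)^m .
$$
For small $\delta$ the right side is a finite constant. By (5.5), the contribution is $O(e^{n\Psi(0)})$. Since $\Psi(0)=\Psi(\zeta)$, the bound (5.8) shows that the event has probability $O(n^{2-\theta})$, which tends to zero. $\square$

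*Proof of Theorem 5.1.* Claim (i) and the first part of (ii) follow from Proposition 5.3.

In the ordered case $t|V|\to\beta\zeta$ in probability. By Proposition 1.1, given the components, $\sigma|_V$ has law $M_{|V|,t}$. Theorem 4.2 applies along every sequence $m=m(n)$ with $m/n\to\zeta$, and gives the total variation statement in (iii).

Proposition 4.1 then gives the joint limit of the short and the long cycles in $V$. Every cycle outside $V$ lies in a smaller component, so the longest of them has length $o(n)$ in probability. These cycles do not affect the limit in (ii). $\square$

**Remark 5.4.** The bounds (5.7)–(5.9) also give the free energy for all real $\theta>0$. Before reweighting we have $\mathbb E\,\theta^{\ell(\sigma)}=e^{-t\binom n2}n!\,t^nW_n$, so
$$
\lim_{n\to\infty}\frac1n\log\mathbb E\,\theta^{\ell(\sigma)}
=\log\beta-1-\frac\beta2+\max_{[0,1]}\Psi .
$$

## §6. Appendix: the maxima of the function $\Psi$

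*Proof of Lemma 5.2.* Differentiation gives $\psi'(\rho)=v-\log v$, with $v=v(\rho)$. Together with (2.5), this yields
$$
\Psi'(y)=(b-\log b)-(v-\log v),\qquad b=b(\beta y),\quad v=v(1-y),
$$
for $0<y<1$. The function $u-\log u$ is strictly decreasing on $(0,1]$, and $b<1$. So $\Psi'(y)$ has the sign of $\beta(1-y)/\theta-b(\beta y)$. This is also the sign of $\beta-\varphi(y)$, where
$$
\varphi(y)=\frac1y\log\frac{1+(\theta-1)y}{1-y}
=\int_0^1\Big(\frac{\theta-1}{1+(\theta-1)yu}+\frac1{1-yu}\Big)\,du .
$$
The critical points of $\Psi$ in $(0,1)$ are therefore the roots of (0.2). At each of them
$$
\beta(1-y)/\theta=b(\beta y)<1,
\tag{6.1}
$$
which proves the last claim of the lemma. Note that $\varphi(0+)=\theta$ and $\varphi(1-)=\infty$.

Let $\theta\le2$. The integrand equals $\theta/[(1+(\theta-1)yu)(1-yu)]$, which is strictly increasing in $yu$. Hence $\varphi$ is strictly increasing. The unique maximum point is $0$ for $\beta\le\theta$, and is the unique root of (0.2) for $\beta>\theta$.

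Let $\theta>2$. Then $\varphi$ is strictly convex and $\varphi'(0+)<0$. For $\beta\le\min\varphi$ the unique maximum point is $0$. For $\beta\ge\theta$ it is the unique root of (0.2).

It remains to consider $\min\varphi<\beta<\theta$. In this range $\Psi$ has two local maxima, at $0$ and at the larger root $\zeta$ of (0.2). For every $\beta<\theta$,
$$
\psi(\rho)=\rho+\frac{\beta\rho^2}{2\theta}-\rho\log\frac{\beta\rho}\theta .
\tag{6.2}
$$
We have $(\log S)'(y)=\frac12+(b(y)-1)/y$. Using this, (6.1), (6.2) and $\Psi'(\zeta)=0$, we obtain
$$
\frac d{d\beta}\big(\Psi(\zeta)-\Psi(0)\big)=\frac{\theta-1}{2\theta}\,\zeta^2>0 .
\tag{6.3}
$$

Now take $\beta=\beta_c$, and put $y_c=(\theta-2)/(\theta-1)$ and $\rho=1-y_c=1/(\theta-1)$. Then $\varphi(y_c)=\beta_c$ and
$$
\beta_cy_c=2\log(\theta-1),\qquad S(\beta_cy_c)=\theta/\beta_c .
$$
Since $S(y)>1$ for $y>0$, it follows that $\beta_c<\theta$. By (6.2),
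$$
\Psi(y_c)-\Psi(0)=-\frac{\beta_c(1-\rho^2)}{2\theta}-\rho\log\rho
=-\frac{\beta_cy_c\,\rho}2+\rho\log(\theta-1)=0 .
$$
By Rolle's theorem, (0.2) has another root in $(0,y_c)$. Thus $\min\varphi<\beta_c<\theta$, and $y_c$ is the larger root. By (6.3), the difference $\Psi(\zeta)-\Psi(0)$ has the sign of $\beta-\beta_c$. This completes the proof. $\square$
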